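\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, amsfonts}
\usepackage{enumitem}
\newtheorem{thm}{Theorem}
\newtheorem{lma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Gap theorems and Ricci pinching]{Gap theorems and Ricci pinching for expanding Ricci solitons and Type III Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E20; Secondary 53C21, 53C24}

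\begin{abstract}
We prove that the scalar curvature of a non-flat expanding gradient Ricci soliton with nonnegative Ricci curvature and dimension $n\geq 3$ cannot decay faster than quadratically. No bound on the curvature tensor is assumed. It follows that gradient expanders with pinched Ricci curvature are flat in every dimension $n\geq 3$, which answers a question of Chow, Lu and Ni. We then remove the self-similarity: every complete immortal Ricci flow of dimension $n\geq3$ with $|\Rm|\leq \Lambda/t$ and uniformly pinched Ricci curvature is flat. A gap theorem for Type III flows with nonnegative Ricci curvature is also given.
\end{abstract}

\maketitle

\section{Introduction}

A connected Riemannian manifold $(M^n,g)$ with a smooth function $f$ is called an expanding gradient Ricci soliton, or a gradient expander, if
\be\label{soliton}
\Ric+\na^2f=-\frac12 g.
\ee
It is complete if the metric $g$ is. We write $S$ for the scalar curvature, $r$ for the distance from a fixed point, $\omega_n$ for the volume of the unit ball of $\R^n$, and $\Delta_f:=\Delta-\la\na f,\na\,\cdot\,\ra$. The potential $f$ is normalized by $S+|\na f|^2=-f$, and we put $v:=\frac n2-f$.

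Each complete expander generates a self-similar solution of Hamilton's Ricci flow
\be\label{RF}
\frac{\partial g(t)}{\partial t}=-2\Ric(g(t)),\qquad t\in(0,\infty).
\ee
A solution of \eqref{RF} is of Type III if $|\Rm|\leq\Lambda/t$ for some constant $\Lambda$. Expanders are the expected models for the long time behavior of such solutions (see \cite{Hamilton-1995} and \cite{ChenZhu}).

A gap theorem says that a space whose curvature decays fast enough is flat. Chen-Deruelle \cite{ChenDeruelle} proved one for gradient expanders with $\Ric\geq0$ and $r^2|\Rm|\to0$. Chan obtained a lower bound for the scalar curvature, and showed that in dimension three the decay of $S$ is all that is needed.

\begin{thm}\cite{Chan}\label{Chan thm}
Let $(M^n,g,f)$ be a complete noncompact gradient expander.
\begin{enumerate}[label=(\alph*)]
\item If $M$ is not flat, $S\geq0$ and $f$ is proper, then $S\geq Cv^{1-\frac n2}e^{-v}$ for some $C>0$.
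\item If $n=3$ and $r^2S\to0$, or if $n\geq5$ is odd and $r^2|\Rm|\to0$, then $M$ is isometric to $\R^n$.
\end{enumerate}
\end{thm}

Gap theorems are closely tied to the Ricci pinching condition
\be\label{pinch}
\Ric\geq\varepsilon Sg\geq0\quad\text{for some constant }\varepsilon>0,
\ee
because \eqref{pinch} forces the scalar curvature of a gradient expander to decay exponentially. Chow-Lu-Ni \cite[Problem 9.62]{ChowLuNi} asked whether a non-flat gradient expander of dimension $n\geq3$ can satisfy \eqref{pinch}. The answer is negative for $n=3$ by Ma \cite{Ma}, and for $n=4$ by Deruelle \cite{Deruelle}. In higher dimensions these papers need further assumptions. Deng-Zhu settled the K\"ahler case.

\begin{thm}\cite{DengZhu}\label{DZ thm}
A complete K\"ahler gradient expander of complex dimension at least two with $\Ric\geq0$ and $r^2S\to0$ is flat. In particular, it is flat if \eqref{pinch} holds.
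\end{thm}

The difficulty for $n\geq5$ is that fast decay of $S$ can at best make the asymptotic cone Ricci flat. In these dimensions a Ricci flat cone need not be flat, even when its link is a sphere. Our first main result avoids the asymptotic cone altogether. It assumes nothing about the full curvature tensor.

\begin{thm}\label{lower bound}
There is an absolute constant $c_*>0$ with the following property. Let $(M^n,g,f)$ be a complete gradient expander with $n\geq3$ and $\Ric\geq0$. Then for every $s\geq\min_Mv$,
\be\label{main estimate}
\max_{\{v=s\}}S\geq\frac{c_*}{s}\,\sup_MS.
\ee
\end{thm}

\begin{remark}
Here $v\sim r^2/4$, so the rate in \eqref{main estimate} is attained by Bryant's positively curved expanders \cite{Bryant}. The estimate fails for $n=2$, where $Se^v$ is constant. The maximum cannot be replaced by the minimum, as the product of a two dimensional expander with $\R^{n-2}$ shows (see \cite{ChanLee} for examples with positive curvature operator). By the examples of Feldman-Ilmanen-Knopf \cite{FIK}, $\Ric\geq0$ cannot be weakened to $S\geq0$.
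\end{remark}

As a consequence, the K\"ahler condition in Theorem \ref{DZ thm} is unnecessary.

\begin{cor}\label{gap expander}
Let $(M^n,g,f)$ be a complete gradient expander with $n\geq3$ and $\Ric\geq0$. Then
$$\sup_MS\leq\frac1{4c_*}\limsup_{x\to\infty}r^2S.$$
In particular, if $\lim_{x\to\infty}r^2S=0$, then $M$ is isometric to $\R^n$.
\end{cor}

We also answer the question of Chow-Lu-Ni in all dimensions. The pinching constant may even decay.

\begin{cor}\label{pinched expander}
Let $(M^n,g,f)$ be a complete gradient expander with $n\geq3$ and $\Ric\geq0$. Suppose that for some $a>2$,
$$\Ric\geq\frac a{r^2}\,Sg$$
outside a compact set. Then $M$ is isometric to $\R^n$. In particular this holds under \eqref{pinch}.
\end{cor}

\begin{remark}
The constant $2$ cannot be lowered. On Bryant's positively curved expanders the least eigenvalue of $\Ric$ is asymptotic to $2S/r^2$.
\end{remark}

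We next turn to flows which are not self-similar. Hamilton conjectured that a complete three manifold satisfying \eqref{pinch} is compact or flat. After work of Chen-Zhu \cite{ChenZhu} and Lott \cite{Lott}, this was proved by Deruelle-Schulze-Simon \cite{DSS1} and Lee-Topping \cite{LeeTopping1}. The proof has two parts. One constructs a Type III flow satisfying \eqref{pinch} uniformly in time, and then one shows that such a flow is flat. In higher dimensions both parts have been carried out under PIC1 pinching, a condition on the whole curvature tensor which implies \eqref{pinch}. The flow was constructed by Lee-Topping \cite{LeeTopping2}. Its flatness was shown by Deruelle-Schulze-Simon \cite{DSS2} for Euclidean volume growth, and by Deruelle-Lee-Schulze-Simon-Topping \cite{DLSST} in general. See \cite{LiuNi} and \cite{DengJi} for recent results on Ricci pinched K\"ahler manifolds, and \cite{DengWangZhang} for ancient flows.

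Our second main result is that the flatness part holds in every dimension under Ricci pinching alone.

\begin{thm}\label{pinched flow}
Let $(M^n,g(t))$, $t\in(0,\infty)$, be a complete Ricci flow with $n\geq3$. Suppose that for some positive constants $\Lambda$ and $\varepsilon$,
$$|\Rm|\leq\frac\Lambda t\quad\text{and}\quad\Ric\geq\varepsilon Sg\geq0\quad\text{on }M\times(0,\infty).$$
Then $g(t)$ is flat.
\end{thm}

\begin{remark}
There is no assumption on the volume growth or the topology, and $|\Rm|$ is not assumed to be controlled by $S$. Together with the existence theorems of \cite{LeeTopping1} and \cite{LeeTopping2}, Theorem \ref{pinched flow} contains Hamilton's pinching conjecture and the PIC1 pinching theorem of \cite{DLSST}. It does not settle Ni's question \cite{Ni} about a single Ricci pinched metric in dimension $n\geq4$, since we require \eqref{pinch} at all times.
\end{remark}

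Corollary \ref{gap expander} extends to flows as well.

\begin{thm}\label{gap flow}
Let $(M^n,g(t))$, $t\in(0,\infty)$, be a complete Ricci flow with $n\geq3$, $\Ric\geq0$ and $|\Rm|\leq\Lambda/t$. Suppose that $g(1)$ has Euclidean volume growth and satisfies $\lim_{x\to\infty}r^2S=0$. Then $(M,g(t))$ is isometric to $\R^n$ for every $t$.
\end{thm}

\begin{remark}
The product of a positively curved two dimensional expander with a flat torus shows that the volume condition is needed here.
\end{remark}

The function $Se^v$ and its relatives have long been used in maximum principle arguments on solitons (see \cite{ChowLuYang}, \cite{Deruelle} and \cite{Chan}). The observation behind Theorem \ref{lower bound} is that at a critical point of $Se^v$ where $\na v\neq0$, the number $S/2$ is an eigenvalue of $\Ric$. If $\Ric\geq0$, this gives $2|\Ric|^2\leq S^2$ at that point. The K\"ahler and PIC1 conditions give this inequality everywhere, but the maximum principle needs it at one point only.

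Section 2 collects the identities and background facts that we use. Theorem \ref{lower bound} and its corollaries are proved in Section 3. In Section 4 we prove Theorem \ref{gap flow}, using a renormalized entropy to extract an expander from the flow. Theorem \ref{pinched flow} is proved in Section 5.

\section{Preliminaries}

On a gradient expander the following identities hold (see \cite{ChowLuNi} and \cite{Chan}):
\be\label{v identities}
\na^2v=\Ric+\frac12g,\qquad|\na v|^2=v-\frac n2-S,\qquad\Delta_fv=v,
\ee
\be\label{S identities}
\na S=-2\Ric(\na v),\qquad\Delta_fS=-S-2|\Ric|^2.
\ee
The next lemma is well known.

\begin{lma}\label{basic}
Let $(M^n,g,f)$ be a complete gradient expander with $\Ric\geq0$. Then $v$ has exactly one critical point $p_0$, $\lim_{x\to\infty}4v/r^2=1$, and
$$S_0:=\sup_MS=S(p_0)=\min_Mv-\frac n2.$$
If $S_0=0$, then $M$ is isometric to $\R^n$.
\end{lma}

\begin{proof}
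Since $\na^2v\geq\frac12g$, the function $v$ has a unique critical point $p_0$, and $v\geq v(p_0)+\frac14d(p_0,\cdot)^2$. The matching upper bound follows from $|\na\sqrt v|\leq\frac12$. Every integral curve of $\na v$ tends to $p_0$ in backward time, and $S$ is nonincreasing along it by \eqref{S identities}. Hence $S_0=S(p_0)$, which equals $v(p_0)-\frac n2$ by \eqref{v identities}. If $S_0=0$, then $\na^2v=\frac12g$, and this characterizes $\R^n$.
\end{proof}

Our barrier will be built from the Kummer function
$$F(x):=\int_0^1e^{-sx}(1-s)^{-\frac12}\,ds.$$

\begin{lma}\label{Kummer}
There is a constant $c_*\in(0,\frac1{60}]$ such that for all $x>0$:
\begin{enumerate}[label=(\alph*)]
\item $xF''+(x+\frac32)F'+F=0$;
\item $F'<0<F''$, $\;0<F+F'<F\leq2$, $\;F\geq\frac1{1+x}$, and $F-F''\leq\frac2x$;
\item $F''+F'\leq-4c_*F^2$.
\end{enumerate}
\end{lma}

\begin{proof}
The left side of (a) is the integral over $[0,1]$ of $\frac d{ds}\big(s(1-s)^{1/2}e^{-sx}\big)$, so it vanishes. The inequalities in (b) are read off from the integrals. For the last two, note that $F\geq\frac{1-e^{-x}}x$ and $F-F''=\int_0^1(1+s)(1-s)^{1/2}e^{-sx}ds$. Finally,
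$$-(F''+F')=\int_0^1s(1-s)^{\frac12}e^{-sx}\,ds.$$
The quotient of this function by $F^2$ is continuous and positive on $[0,\infty)$ and tends to $1$ at infinity. This gives (c).
\end{proof}

In the rest of this section, $(M^n,g(t))$ is a complete Ricci flow with
\be\label{III}
\Ric\geq0\quad\text{and}\quad|\Rm|\leq\frac\Lambda t\quad\text{on }M\times(0,\infty).
\ee
Distances, balls and volumes at time $t$ carry the subscript $t$. Since $|\Ric|\leq S$,
\be\label{S evolution}
0\leq(\partial_t-\Delta)S=2|\Ric|^2\leq2S^2.
\ee
By Hamilton's distance estimate \cite{Hamilton-1995} (see also \cite[Lemma 8.3]{Perelman}), there is $c_0=c_0(n,\Lambda)$ such that
\be\label{distortion}
d_s-c_0\sqrt t\leq d_t\leq d_s\qquad\text{for }0<s\leq t.
\ee
The volume element is nonincreasing, so
\be\label{volume distortion}
\Vol_tB_t(x,R)\leq\Vol_sB_s(x,R+c_0\sqrt t)\qquad\text{for }0<s\leq t.
\ee
By the shrinking balls lemma of Simon-Topping \cite{SimonTopping}, \eqref{volume distortion} also holds on an incomplete flow satisfying \eqref{III}, provided that the ball on the right is relatively compact.

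By \eqref{distortion}, $d_t$ converges uniformly as $t\to0$ to a metric $d_0$ which induces the topology of $M$, and \eqref{distortion} holds for $s=0$.

\begin{definition}
A complete flow satisfying \eqref{III} is \emph{conical}, with vertex $p$ and volume constant $\theta>0$, if $(M,d_0)$ is a metric cone with vertex $p$ and
\be\label{conical volume}
\theta R^n\leq\Vol_tB_t(p,R)\leq\theta(R+c_0\sqrt t)^n\qquad\text{for all }R,t>0.
\ee
We then write $\rho:=d_0(p,\cdot)$.
\end{definition}

This notion is invariant under parabolic rescaling. By the Bishop-Gromov inequality, the lower bound in \eqref{conical volume} holds at every center. By \cite{CheegerGromovTaylor} and Shi's estimates (see \cite{ChowLuNi}), the metrics $t^{-1}g(t)$ therefore have uniformly bounded geometry. That is, their injectivity radii are bounded below and each derivative of their curvature is bounded, independently of $t$.

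\begin{lma}\label{blowdown}
Suppose that \eqref{III} holds and $\theta:=\lim_{R\to\infty}R^{-n}\Vol_1B_1(p,R)>0$. Then for some $t_i\to\infty$, the pointed flows $(M,t_i^{-1}g(t_it),p)$ converge smoothly to a conical flow with volume constant $\theta$. If $\theta=\omega_n$, then $(M,g(t))$ is isometric to $\R^n$ for every $t$.
\end{lma}

\begin{proof}
Yokota \cite{Yokota} showed that the asymptotic volume ratio is constant along a complete Ricci flow with bounded curvature and $\Ric\geq0$. Hence $\Vol_tB_t(x,R)\geq\theta R^n$ for all $x$, $t$ and $R$. This gives the last assertion, by the equality case of the Bishop-Gromov inequality. It also allows us to take a limit by Hamilton's compactness theorem \cite{Hamilton-compactness}, and gives the lower bound in \eqref{conical volume}. The upper bound follows from \eqref{volume distortion} with $s=1$.

By Cheeger-Colding \cite{CheegerColding}, a subsequence of $(M,t_i^{-1}g(1),p)$ converges to a metric cone, pointed at its vertex. By \eqref{distortion}, the distance functions of $t_i^{-1}g(1)$ and $t_i^{-1}g(t_it)$ differ by at most $c_0\sqrt t$ for large $i$. Letting $i\to\infty$ and then $t\to0$, we see that the metric $d_0$ of the limit flow is this cone.
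\end{proof}

\section{Proof of Theorem \ref{lower bound}}

We restate the result to be proved, with $c_*$ as in Lemma \ref{Kummer}.

\begin{thm*}
Let $(M^n,g,f)$ be a complete gradient expander with $n\geq3$ and $\Ric\geq0$. Then $\max_{\{v=s\}}S\geq c_*S_0/s$ for every $s\geq\min_Mv$, where $S_0=\sup_MS$.
\end{thm*}

\begin{proof}
By Lemma \ref{basic}, we may assume that $S_0>0$ and $s>\min v=S_0+\frac n2$. Define
$$x:=v-\frac n2-\frac{S_0}2\geq\frac{S_0}2,\qquad\psi(v):=c_*S_0F(x),\qquad U:=\big(S-\psi(v)\big)e^v.$$
Since $\psi\leq S_0/30$, we have $U(p_0)>0$. We claim that $U$ has no positive local maximum. Granting this, the maximum of $U$ over the compact set $\{v\leq s\}$ is attained on $\{v=s\}$. At that point
$$S>\psi(s)\geq\frac{c_*S_0}{1+x}\geq\frac{c_*S_0}s,$$
as desired.

Suppose that $U$ has a positive local maximum at $z$. Put
$$E(v):=U(z)e^{-v}>0,\qquad\phi:=\psi+E,\qquad\eta:=\phi+\phi'=\psi+\psi'.$$
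Then $S\leq\phi(v)$ near $z$, with equality at $z$. By Lemma \ref{Kummer}(b), $0<\eta<\psi\leq S_0/30$.

\medskip\noindent\textbf{Case 1.} $\na v(z)=0$.

Then $z=p_0$ and $\phi=S_0$ at $z$. Differentiating the first identity in \eqref{S identities} gives $\na^2S=-2\Ric\circ\na^2v$ at $z$. Hence
$$0\leq\na^2\big(\phi(v)-S\big)=(2\Ric+\phi'g)\circ\Big(\Ric+\frac12g\Big).$$
The two factors commute and the second is positive definite. So $2\Ric\geq-\phi'g=(S_0-\eta)g$. Taking the trace, we get $\eta\geq(1-\frac2n)S_0\geq S_0/3$, a contradiction.

\medskip\noindent\textbf{Case 2.} $\na v(z)\neq0$.

At $z$ we have $\na S=\phi'\na v$. By \eqref{S identities}, $-\phi'/2$ is an eigenvalue of $\Ric$. The other eigenvalues are nonnegative and their sum is $\phi+\phi'/2$. Therefore
\be\label{key}
2|\Ric|^2\leq2\Big(\frac{\phi'}2\Big)^2+2\Big(\phi+\frac{\phi'}2\Big)^2=\phi^2+\eta^2.
\ee
By \eqref{v identities}, \eqref{S identities} and \eqref{key}, at $z$
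\be\label{N positive}
0\leq\Delta_f\big(\phi(v)-S\big)\leq\mathcal N[\phi],
\ee
where
$$\mathcal N[\phi]:=\Big(v-\frac n2-\phi\Big)\phi''+v\phi'+\phi+\phi^2+(\phi+\phi')^2.$$
Since $E''=-E'=E$, the terms in $E^2$ and $vE$ cancel, and
\be\label{N split}
\mathcal N[\phi]=\mathcal N[\psi]+E\Big(\psi-\psi''+1-\frac n2\Big).
\ee
By Lemma \ref{Kummer}(b), $\psi-\psi''\leq2c_*S_0/x\leq4c_*<\frac12$. As $n\geq3$, the last term in \eqref{N split} is negative. Using Lemma \ref{Kummer}(a), and then (b) and (c), we find
\begin{align*}
\mathcal N[\psi]&=\frac{S_0}2(\psi''+\psi')+\frac{n-3}2\psi'-\psi\psi''+\psi^2+\eta^2\\
&\leq\frac{c_*S_0^2}2(F''+F')+2c_*^2S_0^2F^2\leq0.
\end{align*}
Thus $\mathcal N[\phi]<0$, which contradicts \eqref{N positive}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{gap expander}}]
Let $s\to\infty$ in \eqref{main estimate} and apply Lemma \ref{basic}.
\end{proof}

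\begin{proof}[\textbf{Proof of Corollary \ref{pinched expander}}]
Fix $b\in(1,\frac a2)$ and parametrize the integral curves of $\na v$ by $v$. By \eqref{S identities} and Lemma \ref{basic}, outside a compact set
$$\frac{dS}{dv}=-\frac{2\Ric(\na v,\na v)}{|\na v|^2}\leq-\frac{2a}{r^2}S\leq-\frac bvS.$$
Hence $S\leq Cv^{-b}$, so $r^2S\to0$ and Corollary \ref{gap expander} applies.
\end{proof}

\section{Proof of Theorem \ref{gap flow}}

Theorems \ref{pinched flow} and \ref{gap flow} will both be reduced to the following statement.

\begin{prop}\label{rigidity}
Let $(M^n,g(t))$, $n\geq3$, be a conical flow with vertex $p$ and volume constant $\theta$. Suppose that for every $l\geq0$ there is a constant $C_l$ such that
\be\label{decay}
tS\leq C_l\Big(\frac{\sqrt t}\rho\Big)^l\qquad\text{on }(M\setminus\{p\})\times(0,\infty).
\ee
Then $\theta=\omega_n$.
\end{prop}

The hypotheses of Proposition \ref{rigidity} are in force in the next three lemmas. We first improve \eqref{decay} to Gaussian decay.

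\begin{lma}\label{Gaussian}
As $t\to0$, $g(t)$ converges locally smoothly on $M\setminus\{p\}$ to a Ricci flat cone metric $g_C$ with radial function $\rho$ and smooth closed link. For all $b\in(0,1)$ and $k\geq0$,
\be\label{Gaussian estimate}
\big|\na_C^k\big(g(t)-g_C\big)\big|_{g_C}\leq C_{k,b}\,t^{-\frac k2}e^{-\frac{b\rho^2}{4t}}\qquad\text{on }\{\rho\geq\tfrac12\sqrt t\},
\ee
and $g(t)$ is uniformly equivalent to $g_C$ on this set.
\end{lma}

\begin{proof}
On a ball $B_t(x,\sqrt t)$ the function $\rho$ differs from $\rho(x)$ by at most $(1+c_0)\sqrt t$. We interpolate on such balls between $|\Ric|\leq S$ and Shi's estimates. By \eqref{decay}, this gives
$$|\na^k\Ric|\leq C_{k,l}\,t^{-1-\frac k2}\Big(\frac{\sqrt t}\rho\Big)^l\qquad\text{for all }k,l.$$
Integrating \eqref{RF} in time, we see that $g(t)$ converges locally smoothly on $M\setminus\{p\}$ to a Ricci flat metric $g_C$. We also obtain the uniform equivalence, and \eqref{Gaussian estimate} with any power of $\sqrt t/\rho$ in place of the exponential. The distance of $g_C$ agrees locally with $d_0$. So the dilations of the cone form a one parameter group of homotheties of $g_C$. Its generator $\rho\partial_\rho$ is a smooth vector field of length $\rho$. Hence $\rho$ and the link are smooth.

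Let $\xi:=\rho^2/4t$ and $\mathcal P:=\partial_t-\Delta-\frac1{2t}$. By the estimates just obtained, as $\xi\to\infty$,
$$\mathcal P\big(t^{-1}e^{-b\xi}\big)=t^{-2}e^{-b\xi}\big(b(1-b)\xi+O(1)\big),\qquad\mathcal P\big(t\rho^{-6}\big)=\rho^{-6}\Big(\frac12+O(\xi^{-1})\Big).$$
Choose $\xi_0$ so that both expressions are positive on $\{\xi\geq\xi_0\}$, and so that $\mathcal PS\leq0$ there. The latter is possible by \eqref{S evolution} and \eqref{decay}. Choose $A$ with $tS\leq Ae^{-b\xi_0}$ everywhere. For $\delta>0$ consider the inequality
$$S\leq At^{-1}e^{-b\xi}+\delta t\rho^{-6}.$$
It holds on $\{\xi\leq\xi_0\}$. By \eqref{decay}, it holds for all small $t$, and also for large $\rho$ on any bounded time interval. By the maximum principle it holds everywhere. Letting $\delta\to0$, we get $tS\leq Ae^{-b\xi}$. Since $b<1$ is arbitrary, repeating the interpolation and the integration in time gives \eqref{Gaussian estimate}.
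\end{proof}

We now pass to self-similar variables. Fix a smooth function $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Let $\tau:=\log t$, and let $\Psi_\tau$ be the diffeomorphisms of $M$ generated by the time dependent field $\frac12\chi(2e^{-\tau/2}\rho)\rho\partial_\rho$, with $\Psi_0$ the identity. On $\{\rho\geq1\}$, $\Psi_\tau$ is the dilation by $\sqrt t$. The metrics $h=h_\tau:=t^{-1}\Psi_\tau^*g(t)$ satisfy
\be\label{normalized flow}
\partial_\tau h=-2\Ric(h)-h+L_Vh.
\ee
Here $V=\frac12\rho\partial_\rho$ on $\{\rho\geq1\}$. On $\{\rho\leq2\}$, the field $V$ and its derivatives are bounded with respect to $h_\tau$, uniformly in $\tau$.

We write $O_*$ for any family of tensors $A_\tau$ with
$$|\na^kA_\tau|_{h_\tau}\leq C_{k,b}\,e^{-b\rho^2/4}\qquad\text{for all }k\geq0,\ b\in(0,1),\ \tau\in\R.$$
Polynomial factors in $\rho$ are absorbed by this notation. By Lemma \ref{Gaussian}, $h-g_C=O_*$ on $\{\rho\geq1\}$, and $\partial_\tau h=O_*$ on $M$.

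For a metric $h$ and a function $v$, set
$$T(h,v):=\Ric-\na^2v+\frac12h,\qquad Q(h,v):=2\Delta v+|\na v|^2-S-v-\frac n2.$$
The contracted Bianchi identity gives
\be\label{Bianchi}
\dv(e^vT)=-\frac12e^v\na Q.
\ee
Both $T$ and $Q$ vanish at $(g_C,v_C)$, where $v_C:=\frac{\rho^2}4+\frac n2$. Let $\bar v:=\chi(\rho)v_C$. Then $Q(h,\bar v)=O_*$.

\begin{lma}\label{potential}
There is a family of functions $v=v_\tau$, differentiable in $\tau$, such that $Q(h,v)=0$, $v-\bar v=O_*$ and $\partial_\tau v=O_*$.
\end{lma}

\begin{proof}
We begin with a linear estimate. Let $z$ be a bounded solution of
\be\label{linear}
\Delta z+\la\na\bar v+Z,\na z\ra-\beta z=\zeta,
\ee
where $Z$ is bounded, $\beta\geq\beta_0>0$ and $|\zeta|\leq Ke^{-b\rho^2/4}$ with $b\in(0,1)$. We claim that $|z|\leq CKe^{-b\rho^2/4}$. For small $\gamma>0$, the proper function $(1+\bar v)^\gamma$ is a supersolution of the homogeneous equation. Adding small multiples of it to a barrier justifies the maximum principle, which gives $|z|\leq K/\beta_0$. Outside a fixed compact set, the operator in \eqref{linear} sends $e^{-b\rho^2/4}$ to a function which is at most $-e^{-b\rho^2/4}$. A second comparison proves the claim.

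With $v=\bar v+2\log w$, the equation $Q(h,v)=0$ becomes
$$4\Delta w+4\la\na\bar v,\na w\ra-2w\log w+Q(h,\bar v)w=0.$$
If $2K\geq\sup|Q(h,\bar v)|$, the constants $e^{-K}$ and $e^K$ are a subsolution and a supersolution. Solving on an exhaustion of $M$, we obtain a solution with $e^{-K}\leq w\leq e^K$. The function $z=w-1$ solves \eqref{linear} with $Z=0$, $\beta=\frac{w\log w}{2(w-1)}$ and $\zeta=-\frac14Q(h,\bar v)w$. So it has Gaussian decay. Interior estimates on balls of radius $(1+\rho)^{-1}$ lose only powers of $\rho$. Hence $v-\bar v=O_*$.

For $|\tau'-\tau|\leq1$, the difference $z=v_{\tau'}-v_\tau$ satisfies, with respect to $h_\tau$,
$$2\Delta z+\la\na(v_\tau+v_{\tau'}),\na z\ra-z=Q(h_\tau,v_{\tau'})-Q(h_{\tau'},v_{\tau'})=|\tau'-\tau|\,O_*.$$
This is again of the form \eqref{linear}, so the difference quotients are $O_*$. Any limit of them as $\tau'\to\tau$ solves the linearized equation, whose bounded solution is unique by the claim. Therefore $\partial_\tau v$ exists and is $O_*$.
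\end{proof}

Consider the density
$$\mathcal L(h,v):=\Big(S+|\na v|^2+v+\frac n2-1\Big)e^v\,d\mu_h.$$
Up to normalization, this is the integrand of the expander entropy of Feldman-Ilmanen-Ni \cite{FeldmanIlmanenNi}. By Perelman's formula \cite[\S1]{Perelman}, its linearization in a compactly supported direction $(\dot h,\dot v)$ satisfies
\be\label{first variation}
\int_MD\mathcal L_{(h,v)}[\dot h,\dot v]=-\int_M\Big(\la\dot h,T\ra+Q\big(\dot v+\tfrac12\tr\dot h\big)\Big)e^v\,d\mu_h.
\ee
The integral of $\mathcal L$ diverges, so we subtract its first order Taylor polynomial at the cone. With $\chi=\chi(\rho)$, define
$$\mathcal E(\tau):=\int_M\Big\{\mathcal L(h,v)-\chi\,\mathcal L(g_C,v_C)-D\mathcal L_{(g_C,v_C)}\big[\chi(h-g_C),\chi(v-v_C)\big]\Big\}.$$
This is modeled on the relative entropy of two expanders of Deruelle-Schulze \cite{DeruelleSchulze}, and on the mass correction to Perelman's $\lambda$-functional in \cite{DeruelleOzuch}.

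\begin{lma}\label{monotone}
The function $\mathcal E$ is bounded on $\R$, and
$$\frac{d\mathcal E}{d\tau}=2\int_M|T(h,v)|^2e^v\,d\mu_h.$$
\end{lma}

\begin{proof}
On $\{\rho\geq2\}$ the integrand of $\mathcal E$ is a second order Taylor remainder. It is bounded by $e^{\rho^2/4}$ times a product of two $O_*$ terms, hence by $Ce^{-\rho^2/8}$. The set $\{\rho\leq2\}$ has bounded $h_\tau$-volume, and the integrand is bounded there. So $\mathcal E$ is bounded.

Let $(\dot h,\dot v):=(\partial_\tau h,\partial_\tau v)=O_*$. The same estimate lets us differentiate under the integral:
\be\label{derivative of E}
\frac{d\mathcal E}{d\tau}=\int_M\Big\{D\mathcal L_{(h,v)}[\dot h,\dot v]-D\mathcal L_{(g_C,v_C)}[\chi\dot h,\chi\dot v]\Big\}.
\ee
On the right side, replace $(\dot h,\dot v)$ by $(1-\chi(\rho/R))(\dot h,\dot v)$. Then \eqref{first variation} applies to both terms. The second integrates to zero, because $T$ and $Q$ vanish on the cone. The integrand in \eqref{derivative of E} remains bounded by $Ce^{-\rho^2/8}$ uniformly in $R$, and so does $|\dot h||T|e^v$, since $T=O_*$. Letting $R\to\infty$ and using $Q=0$, we get
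$$\frac{d\mathcal E}{d\tau}=-\int_M\la\partial_\tau h,T\ra e^v\,d\mu_h.$$
By \eqref{normalized flow}, $\partial_\tau h=-2T+L_{V-\na v}h$, and $V-\na v=O_*$. The Lie derivative contributes nothing, by \eqref{Bianchi} and integration by parts.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{rigidity}}]
By Lemma \ref{monotone}, $\int_M|T|^2e^vd\mu_h\to0$ along some sequence $\tau_i\to\infty$. A subsequence of $(M,h_{\tau_i},v_{\tau_i},p)$ converges smoothly to a complete limit on which $T=0$. The limit is a gradient expander with $\Ric\geq0$. It satisfies $r^2S\to0$ by \eqref{decay} and \eqref{distortion}, so it is $\R^n$ by Corollary \ref{gap expander}. Passing to the limit in \eqref{conical volume} gives $\theta R^n\leq\omega_nR^n\leq\theta(R+c_0)^n$ for all $R$. Hence $\theta=\omega_n$.
\end{proof}

To verify \eqref{decay} in the setting of Theorem \ref{gap flow}, we use the local maximum principle of Lee-Tam.

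\begin{lma}\cite[Theorem 1.1]{LeeTam}\label{LT}
Let $g(t)$, $t\in[0,1]$, be a smooth Ricci flow with $\Ric\leq\alpha/t$, and let $B_{g(0)}(x,2)$ be relatively compact. Let $\varphi\leq\alpha/t$ be a smooth function with $(\partial_t-\Delta)\varphi\leq L\varphi$ wherever $\varphi>0$, where $L\leq\alpha/t$ is continuous. Suppose that $\varphi(\cdot,0)\leq0$ on $B_{g(0)}(x,2)$. Then for every $l>\alpha+1$ there is $t_*=t_*(n,\alpha,l)>0$ such that $\varphi(x,t)\leq t^l$ for $t\leq t_*$.
\end{lma}

\begin{proof}[\textbf{Proof of Theorem \ref{gap flow}}]
Let $g_\infty(t)$ be the conical limit given by Lemma \ref{blowdown}. It is also the limit of the flows $g_i(t):=t_i^{-1}g(1+t_it)$, which are smooth for $t\geq0$. By Lemma \ref{blowdown} and Proposition \ref{rigidity}, it suffices to prove \eqref{decay} for $g_\infty$. By scaling, we need only consider a point $x$ with $\rho(x)=4$, as long as the constants depend only on $n$, $\Lambda$ and $l$.

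Let $x_i\to x$. By \eqref{distortion}, $d_{g_i(0)}(p,x_i)\to4$. Since $r^2S\to0$ for $g(1)$, there are $\delta_i\to0$ such that $S_{g_i(0)}\leq\delta_i$ on $B_{g_i(0)}(x_i,2)$. Let $y_i(t):=\delta_i/(1-2\delta_it)$, so that $y_i'=2y_i^2$. By \eqref{S evolution}, the function $\varphi:=S_{g_i}-y_i$ satisfies $(\partial_t-\Delta)\varphi\leq4S\varphi$ wherever it is positive. We apply Lemma \ref{LT} and let $i\to\infty$. For every large $l$ this gives $S_{g_\infty}(x,t)\leq t^l$ when $t\leq t_*(n,\Lambda,l)$. Together with $tS\leq C(n)\Lambda$, this proves \eqref{decay}.
\end{proof}

\section{Proof of Theorem \ref{pinched flow}}

It remains to prove the following.

\begin{thm*}
A complete Ricci flow $(M^n,g(t))$, $t\in(0,\infty)$, with $n\geq3$, $|\Rm|\leq\Lambda/t$ and $\Ric\geq\varepsilon Sg\geq0$ is flat.
\end{thm*}

We first remove any collapsing by lifting the flow through the exponential map. This is a classical device, and a lifting argument serves the same purpose for PIC1 pinched flows in \cite{DLSST}.

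\begin{lma}\label{lifting}
Let $(M,g(t))$ be as in the theorem and $x\in M$. Then there is a complete pointed flow $(\tilde M,\tilde g(t),\tilde x)$ which satisfies the same hypotheses, has Euclidean volume growth, and has $|\Rm_{\tilde g}|(\tilde x,t)=|\Rm_g|(x,t)$ for all $t$.
\end{lma}

\begin{proof}
All constants in this proof depend only on $n$ and $\Lambda$. Let $t_1$ be large. By Rauch's theorem there is $a>0$ such that the exponential map of $g(t_1)$ at $x$ is a local diffeomorphism on the ball $D\subset T_xM$ of radius $a\sqrt{t_1}$, and pulls $g(t_1)$ back to a metric within a factor $2$ of the Euclidean one. Pull the whole flow back to $D$ by this map. For $t\leq t_1$ we have $g(t)\geq g(t_1)$, so $B_t(0,\frac a2\sqrt{t_1})$ is relatively compact in $D$.

Choose $\sigma\in(0,1)$ with $(1+c_0)\sqrt\sigma\leq\frac a2$. The metrics $g(t)$ with $t\in[\sigma t_1,t_1]$ are uniformly equivalent. Hence on $D$
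$$\Vol_{\sigma t_1}B_{\sigma t_1}(0,\sqrt{\sigma t_1})\geq ct_1^{n/2}.$$
By the local form of \eqref{volume distortion}, $\Vol_tB_t(0,\frac a2\sqrt{t_1})\geq ct_1^{n/2}$ for all $t\leq\sigma t_1$. The Bishop-Gromov inequality then gives
$$\Vol_tB_t(0,R)\geq c'R^n\qquad\text{for }R\leq\frac a2\sqrt{t_1},\quad t\leq\sigma t_1.$$
By \cite{CheegerGromovTaylor}, the injectivity radius at $0$ at time $1$ is bounded below. As $t_1\to\infty$, the relatively compact balls above have radii tending to infinity. So a subsequence of the lifted flows, pointed at $0$, converges to a complete flow on $(0,\infty)$. This limit has the required properties.
\end{proof}

We shall show that a conical flow satisfying \eqref{pinch} also satisfies \eqref{decay}. An exponential estimate of this kind was obtained by Deruelle-Schulze-Simon \cite{DSS2} when $|\Rm|$ is controlled by $S$. As in their work, the cone is first seen to be almost Euclidean away from its vertex.

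\begin{lma}\label{Reifenberg}
Let $(M,g(t))$ be a conical flow satisfying \eqref{pinch}. For every $\delta>0$ there are $\sigma_\delta>0$ and $R_\delta<\infty$ such that, whenever $\rho(x)\geq R_\delta\sqrt t$,
$$t|\Rm|(x,t)\leq\delta\qquad\text{and}\qquad\Vol_tB_t(x,\ell)\geq(1-\delta)\omega_n\ell^n\quad\text{for }\ell\leq\sigma_\delta\rho(x).$$
\end{lma}

\begin{proof}
Let $\gamma$ be a unit speed ray of $(M,d_0)$ starting at the vertex. By \eqref{distortion} and the triangle inequality, for every $t$ and $m$,
$$\sum_{k=0}^{m-1}\Big(1-d_t\big(\gamma(k),\gamma(k+1)\big)\Big)\leq m-d_t\big(\gamma(0),\gamma(m)\big)\leq c_0\sqrt t.$$
The terms are nonnegative, so they tend to zero. Therefore any limit of the pointed flows $(M,g(t),\gamma(k))$ contains two points whose distance is $1$ at all times.

Suppose that $S>0$ somewhere on such a limit. By the strong maximum principle and \eqref{pinch}, $\Ric>0$ at all later times. Distances then decrease strictly, a contradiction. So the limit is Ricci flat, hence static, hence flat because $|\Rm|\leq\Lambda/t$. It has Euclidean volume growth, so it is $\R^n$. Since $|d_t-d_0|\leq c_0\sqrt t$ for all $t$, the spaces $(M,d_0,\gamma(k))$ converge to $\R^n$ as well.

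Fix $\delta'>0$. Using the dilations of the cone, we conclude that each point of $\{\rho=1\}$ is the center of a $d_0$-ball which is $\delta'$-close to a Euclidean ball, in the scale invariant Gromov-Hausdorff sense. At nearby centers, the balls of the same radius are $2\delta'$-close. As $\{\rho=1\}$ is compact, there is a finite set $\Sigma\subset(0,1)$ such that every $x\neq p$ has a $2\delta'$-close ball of radius $\sigma\rho(x)$ with $\sigma\in\Sigma$. If $\rho(x)/\sqrt t$ is large, then $B_t(x,\sigma\rho(x))$ is $3\delta'$-close by \eqref{distortion}. For small $\delta'$, its volume ratio is at least $1-\delta$ by Colding's volume convergence theorem \cite{Colding}. The Bishop-Gromov inequality gives the same for smaller radii.

Finally, suppose that $\rho(x_i)/\sqrt{t_i}\to\infty$. By the volume estimate, all balls in any limit of $(M,t_i^{-1}g(t_i),x_i)$ have Euclidean volume. So the limit is flat, and $t_i|\Rm|(x_i,t_i)\to0$.
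\end{proof}

We also need a three circles lemma. It is a simple relative of the transformation theorem of Cheeger-Jiang-Naber \cite{CheegerJiangNaber}. For a function $u$ defined near $x$, put
$$N(\ell):=\Big(\frac1{\Vol B(x,\ell)}\int_{B(x,\ell)}|\na u|^2\Big)^{\frac12}.$$

\begin{lma}\label{three circles}
There is $\delta_0=\delta_0(n)>0$ with the following property. Let $(M^n,g)$ be complete with $\Ric\geq0$ and $\Vol B(x,2\ell)\geq(1-\delta_0)\omega_n(2\ell)^n$, and let $\Delta u=n$ on $B(x,2\ell)$. If $N(2\ell)\leq2^{1/8}N(\ell)$ and $\ell\leq\delta_0N(\ell)$, then $N(\ell)\leq2^{1/8}N(\ell/2)$.
\end{lma}

\begin{proof}
Otherwise take counterexamples with $\delta_0\to0$. Rescale the metrics and the functions so that $\ell=1$ and $N(1)=1$, and subtract the mean values. The Laplacians are then constants tending to zero. By \cite{Colding}, the balls converge to the Euclidean ball of radius $2$. Functions with bounded $W^{1,2}$ norms and bounded Laplacians subconverge strongly in $W^{1,2}$ on smaller balls, and their Laplacians pass to the limit \cite{AmbrosioHonda}. We obtain a harmonic function on the Euclidean ball with
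$$N(2)\leq2^{\frac18},\qquad N(1)=1,\qquad N(\tfrac12)\leq2^{-\frac18}.$$
Expanding its gradient in harmonic polynomials gives $N(\ell)^2=\sum_{k\geq0}a_k\ell^{2k}$ with $a_k\geq0$. By the Cauchy-Schwarz inequality, $1=N(1)^2\leq N(2)N(\frac12)\leq1$. Equality forces the sum to have a single term, and then $2^k=N(2)=2^{1/8}$ for an integer $k$. This is impossible.
\end{proof}

The radial Ricci curvature of a cone vanishes. By \eqref{conical volume}, our flow approaches its cone at a definite rate, and pinching turns this into a decay rate for $S$.

\begin{lma}\label{integral decay}
Let $(M^n,g(t))$, $n\geq3$, be a conical flow satisfying \eqref{pinch}. There are constants $C$ and $R_0$ such that
\be\label{integral estimate}
\int_{\{R\leq\rho\leq2R\}}S\,d\mu_t\leq CR^{n-\frac94}\,t^{\frac18}\qquad\text{whenever }R\geq R_0\sqrt t.
\ee
\end{lma}

\begin{proof}
The estimate is scale invariant, and so are the constants in Lemma \ref{Reifenberg}. We may thus take $t=1$. In this proof all quantities refer to $g(1)$. We write $d:=d_1(p,\cdot)$ and $B_R:=B_1(p,R)$.

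\medskip\noindent\textbf{Step 1.} We follow the almost cone argument of Cheeger-Colding \cite{CheegerColding}, keeping track of the rate. By Laplacian comparison, $\mathfrak m:=n-\Delta(d^2/2)$ is a nonnegative measure. Let $\kappa\geq0$ be a smooth function on $[0,\infty)$ which equals $1$ on $[0,4]$ and $0$ on $[5,\infty)$. Then
$$\mathfrak m(B_{4R})\leq\int_M\Big(n\kappa\Big(\frac dR\Big)+\frac dR\,\kappa'\Big(\frac dR\Big)\Big)d\mu.$$
The right side would vanish if $\Vol B_\ell$ were equal to $\theta\ell^n$ for all $\ell$. By \eqref{conical volume}, the two differ by at most $CR^{n-1}$ for $\ell\leq5R$. Integrating by parts in $\ell$, we get $\mathfrak m(B_{4R})\leq CR^{n-1}$.

Let $u$ solve $\Delta u=n$ on $B_{4R}$ with $w:=\frac{d^2}2-u\in W^{1,2}_0(B_{4R})$. Then $-\Delta w=\mathfrak m$, so $w\geq0$. Since $M$ has $\Ric\geq0$ and Euclidean volume growth, it satisfies a Euclidean Sobolev inequality. The usual $L^\infty$ estimate for the Dirichlet problem gives $u\geq-CR^2$, and so $w\leq CR^2$. Hence
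\be\label{w estimate}
\int_{B_{4R}}|\na w|^2\leq\sup w\cdot\mathfrak m(B_{4R})\leq CR^{n+1},\qquad\int_{B_{4R}}w^2\leq CR^{n+3}.
\ee
The function
$$H:=\frac12|\na u|^2-u=-d\la\na d,\na w\ra+\frac12|\na w|^2+w$$
therefore satisfies $\int_{B_{4R}}|H|\leq CR^{n+\frac32}$. By Bochner's formula and \eqref{pinch},
$$\Delta H=|\na^2u|^2-n+\Ric(\na u,\na u)\geq\varepsilon S|\na u|^2.$$
By \cite[Theorem 6.33]{CheegerColding} there is a nonnegative cutoff function, supported in $B_{4R}$ and equal to $1$ on $B_{3R}$, whose Laplacian is bounded by $CR^{-2}$. Integrating against it, we obtain
\be\label{weighted}
\int_{B_{3R}}S|\na u|^2\leq CR^{n-\frac12}.
\ee

\noindent\textbf{Step 2.} We claim that for large $R$,
\be\label{gradient lower bound}
|\na u|(x)\geq cR^{\frac78}\qquad\text{whenever }R\leq\rho(x)\leq2R.
\ee
Together with \eqref{weighted}, this proves the lemma.

Let $\sigma:=\min\{\frac1{100},\frac12\delta_0,\frac12\sigma_{\delta_0}\}$ and $\ell_j:=2^{-j}\sigma R$. Since $\na u=d\na d-\na w$, \eqref{w estimate} gives
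$$|N(\ell)-d(x)|\leq2\sigma R+CR^{\frac12}\qquad\text{for }\ell\in\{\ell_0,2\ell_0\}.$$
Also $d(x)\geq R-c_0$. So for large $R$ we have $N(2\ell_0)\leq2^{1/8}N(\ell_0)$ and $N(\ell_0)\geq R/2$. By Lemmas \ref{Reifenberg} and \ref{three circles} and induction,
$$N(\ell_{j+1})\geq2^{-\frac18}N(\ell_j)\qquad\text{for all }j\geq0.$$
The condition $\ell_j\leq\delta_0N(\ell_j)$ holds at each step, because $N(\ell_j)\geq2^{-j/8}R/2$.

Choose $j$ with $\ell_j\in(\frac12,1]$. Then $N(\ell_j)\geq\frac12R^{7/8}$. As $g(1)$ has bounded geometry, interior estimates give $|\na^2u|\leq CN(\ell_j)$ on $B(x,\ell_j/2)$. Hence for $m\geq1$,
$$|\na u|(x)\geq N(\ell_{j+m})-C2^{-m}N(\ell_j)\geq\big(2^{-\frac m8}-C2^{-m}\big)N(\ell_j).$$
Fixing a large $m$ gives \eqref{gradient lower bound}.
\end{proof}

\begin{lma}\label{exponential}
Under the assumptions of Lemma \ref{integral decay}, $tS\leq Ce^{-c\rho/\sqrt t}$ for some positive constants $C$ and $c$. In particular, \eqref{decay} holds.
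\end{lma}

\begin{proof}
By scaling, it suffices to estimate $S(x,1)$ when $R:=\rho(x)$ is large. Let $D:=d_1(x,\cdot)$ and $\Omega:=\{D<R/4\}$. The function $D$ is $1$-Lipschitz for every $g(t)$ with $t\leq1$. By \eqref{distortion}, $\Omega\subset\{R/2\leq\rho\leq2R\}$. By Lemma \ref{Reifenberg}, $S\leq\frac1{100t}$ on $\Omega\times(0,1]$. With $q:=\frac{17}{16}$, \eqref{integral estimate} then gives
\be\label{Lq}
\int_\Omega S^q\,d\mu_t\leq CR^nt^{\frac1{16}}\qquad\text{for }t\leq1.
\ee

Let $\varphi:=(e^{-D}-e^{-R/4})_+$ and $I(t):=\int_M\varphi^2S^qd\mu_t$. On $\Omega$ we have $|\na\varphi|^2\leq2\varphi^2+2e^{-R/2}$. By \eqref{S evolution}, integration by parts and \eqref{Lq},
\begin{align*}
I'(t)&\leq\frac q{q-1}\int_M|\na\varphi|^2S^q\,d\mu_t+2q\int_M\varphi^2S^{q+1}\,d\mu_t\\
&\leq\Big(C+\frac1{32t}\Big)I(t)+CR^ne^{-\frac R2}t^{\frac1{16}}.
\end{align*}
By \eqref{Lq} again, $t^{-1/32}I(t)\to0$ as $t\to0$. We can therefore integrate from $t=0$, and we get $I(1)\leq CR^ne^{-R/2}$.

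At time $1$, both $S$ and $|\na S|$ are bounded. So $S\geq\frac12S(x,1)$ and $\varphi\geq c$ on a ball of radius $cS(x,1)$ about $x$. Hence $S(x,1)^{q+n}\leq CI(1)$, and the lemma follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{pinched flow}}]
Let $x\in M$, and let $(\tilde M,\tilde g(t),\tilde x)$ be the flow given by Lemma \ref{lifting}. By Lemma \ref{blowdown}, its rescalings converge to a conical flow with volume constant $\theta=\lim_{R\to\infty}R^{-n}\Vol_1B_1(\tilde x,R)$. This conical flow satisfies \eqref{pinch}. By Lemma \ref{exponential} and Proposition \ref{rigidity}, $\theta=\omega_n$. Lemma \ref{blowdown} now shows that $\tilde g(t)$ is flat. Hence $\Rm_g(x,t)=0$ for all $t$.
\end{proof}

\end{document}
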